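\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem,fullpage,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem*{rk}{Remark}
\setlist{topsep=0pt,itemsep=0pt}
\newcommand{\p}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\arb}{\mathbb A}
\newcommand{\gh}{\mathfrak g}
\newcommand{\cP}{\mathcal P}
\newcommand{\cF}{\mathcal F}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\conn}{\leftrightarrow}

\title{Cluster sizes of the arboreal gas on high-dimensional tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We find the joint limit law of the sizes of the largest trees in the low-temperature arboreal gas on a torus of dimension $d\ge7$ with $n$ vertices. There is exactly one giant tree, and its size has $3/2$-stable fluctuations of order $n^{2/3}$. The sizes of the other trees, divided by $n^{2/3}$, converge to a Poisson process with intensity proportional to $x^{-5/2}$. This is the behaviour of supercritical forests on the complete graph, and it answers a universality question of Bauerschmidt, Crawford and Helmuth.
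\end{abstract}

\section{Introduction}

The arboreal gas with parameter $\beta>0$ on a finite graph is the random spanning forest $F$ that equals any given acyclic set of $k$ edges with probability proportional to $\beta^k$. It can also be described as bond percolation conditioned to have no cycle, or as a $q\to0$ limit of the random cluster model. We list the trees of $F$ as $T_1,T_2,\dots$ in decreasing order of size, where the size $|T|$ is the number of vertices.

On the complete graph with $n$ vertices, \L uczak and Pittel \cite{LP} proved that a supercritical random forest has one giant tree, whose size has stable fluctuations of order $n^{2/3}$, and that $|T_2|,|T_3|,\dots$ are all of order $n^{2/3}$. See also \cite{MY}. So what remains after removing the giant looks critical. Easo \cite{Easo} and Ray and Xiao \cite{RX} found an exact form of this phenomenon on wired regular trees, where the finite clusters of the supercritical model are critical percolation clusters. Less is known on lattices. There is no infinite tree on $\Z^2$ \cite{BCHS}. For $d\ge3$ and large $\beta$, Bauerschmidt, Crawford and Helmuth \cite{BCH} proved that the model percolates and found the asymptotics of its two-point functions. Halberstam and Hutchcroft \cite{HH} then studied the number and the ends of the infinite trees.

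In \cite[Section 1.4]{BCH}, it is asked whether the complete-graph law of the ordered cluster sizes is universal, at least in sufficiently high dimensions. As far as we know, even the order of magnitude of $|T_2|$ on a supercritical torus was open. Our main theorem gives a positive answer for $d\ge7$, in the low-temperature regime of \cite{BCH}. Write $\Lambda:=(\Z/L\Z)^d$ and $n:=L^d$. Given $\alpha>0$, let $\xi_1>\xi_2>\cdots$ be the points of a Poisson process on $(0,\infty)$ with intensity $\nu(dx):=\alpha x^{-5/2}\,dx$, and let
\[
 W:=\lim_{\varepsilon\downarrow0}\Big(\sum_{i:\,\xi_i>\varepsilon}\xi_i-\int_\varepsilon^\infty x\,\nu(dx)\Big).
\]
The variable $W$ is centred, spectrally positive and $3/2$-stable.

\begin{thm}\label{thm}
For every $d\ge7$ there is $\beta_0<\infty$ such that for every $\beta\ge\beta_0$ there are constants $\theta,\alpha>0$ for which the arboreal gas on $\Lambda$ satisfies the following as $L\to\infty$.
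\begin{enumerate}
\item For every $k$, the vector $n^{-2/3}(|T_2|,\dots,|T_{k+1}|)$ converges in law to $(\xi_1,\dots,\xi_k)$.
\item Jointly with this convergence, $n^{-2/3}(\theta n-|T_1|)$ converges in law to $W$.
\end{enumerate}
\end{thm}

Here $\theta$ is the percolation probability of \cite{BCH}. To compare with the complete graph at $\beta=b/n$ with $b>1$, recall that there Cayley's formula gives about $(n/b)k^{k-2}e^{-k}/k!$ trees of size $k\ll n$ on average, which corresponds to $\alpha=1/(b\sqrt{2\pi})$. Taking ratios removes the constant $\alpha$ altogether.

\begin{cor}[Universal ratios]\label{cor}
In the setting of Theorem~\ref{thm},
\begin{enumerate}
\item $\p(|T_2|\le xn^{2/3})\to\exp(-\frac23\alpha x^{-3/2})$ for every $x>0$;
\item the variables $(|T_{k+2}|/|T_{k+1}|)^{3k/2}$, $k\ge1$, converge jointly in law to independent uniform variables on $[0,1]$.
\end{enumerate}
\end{cor}

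We use a recursion whose tree case appears in \cite{Easo}. A vertex can reach a wired boundary through at most one of its edges, so its odds of reaching the boundary are a sum over these edges. On a tree this recursion closes. On a general graph we show that it is the balance equation of a loop-erased walk that sometimes backtracks. This gives a version of Wilson's algorithm \cite{Wilson} for the arboreal gas. We then reveal the paths of $F$ between random vertices, as in the stick-breaking approach to uniform spanning trees \cite{Aldous,PR}. The susceptibility $m$ of the unexplored trees turns out to obey $m'\approx-am^3/n$. An equation of this form governs critical percolation in high dimensions \cite{HS}, and here it forces the Poisson law. A split--merge argument, in the spirit of \cite{GKRZ}, shows that only one tree is larger.

\begin{rk}
We need $\beta$ to be large only to apply Theorem~\ref{thm:BCH} below. We need $d\ge7$ because it makes the mixing time $L^2$ smaller than $n^{1/3}$, the typical distance within a tree of size $n^{2/3}$. We expect Theorem~\ref{thm} to hold for $d=5,6$ and for all supercritical $\beta$, but we do not prove this.
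\end{rk}

\section{Path weights via a recursion}

This section constructs the walk and collects its properties on $\Z^d$. We begin with a finite graph that has a weight $\beta_e>0$ on each edge, and we write $\beta^t$ for the product of the weights in a subgraph $t$. For a set of vertices $S$, let $Z(S)$ be the total weight of the spanning forests in which no tree contains two vertices of $S$. Let $\arb_S$ be the corresponding probability measure, which is the arboreal gas with $S$ wired. Call a tree \emph{free} if it misses $S$.

We identify a subgraph with its vertex set when taking unions, and we write $S+u$ for $S\cup\{u\}$. Paths are self-avoiding. A path $\gamma$ has $|\gamma|$ vertices, of which the first is $\gamma^-$ and the last, its \emph{tip}, is $\gamma^+$. The path $\gamma\omega$ is formed by joining $\gamma^+$ to $\omega^-$ by an edge. For a subtree $t$, set
\[
 w_S(t):=\beta^t\,\frac{Z(S\cup t)}{Z(S)}\ \text{ if }t\cap S=\emptyset,\qquad w_S(t):=0\ \text{ otherwise}.
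\]
Then $w_S(t)$ is the probability that $t$ is contained in a free tree. If $e$ is an edge from $t$ to $S$, then $\beta_ew_S(t)$ is the probability that $t$ and $e$ are present. Given either event, the other edges have law $\arb_{S\cup t}$. Write $g_S(x):=w_S(\{x\})$. For any ordering $u_1,u_2,\dots$ of the vertices of $t$, telescoping gives
\begin{equation}\label{eq:prod}
 w_S(t)=\beta^t\prod_i g_{S\cup\{u_1,\dots,u_{i-1}\}}(u_i).
\end{equation}
This is analogous to Lawler's formula for loop-erased random walk \cite{Lawler}. Let $\tau_S(x,y)$ be the sum of $w_S(\gamma)$ over paths from $x$ to $y$, which is the probability that $x$ and $y$ share a free tree. Let $\tau_S^\ell(x,y)$ be the same sum restricted to $|\gamma|\le\ell$, and let $\chi_S(x):=\sum_y\tau_S(x,y)$.

Suppose $u\notin A$. If $u$ is connected to $A$ in a forest counted by $Z(A)$, then we can delete the first edge of the unique connecting path. Writing $Z(\,\cdot\,;\mathcal E)$ for the weight of an event $\mathcal E$, we obtain
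\begin{equation}\label{eq:rec}
 Z(A)=Z(A+u)+\sum_{y\sim u}\beta_{uy}\,Z(A+u;\,y\conn A).
\end{equation}
On a wired tree, dividing by $Z(A+u)$ gives the recursion of \cite[Lemma 2.1]{Easo}.

The \emph{backtracking walk} from $x\notin S$ is the following continuous-time Markov chain on paths, started from the one-vertex path $x$. When the tip is $u$, it steps to each neighbour $y$ at rate $\beta_{uy}$. If $y\in S$, the walk is \emph{absorbed}. If $y$ is on the path, everything after $y$ is erased. Otherwise $y$ is appended. In addition, the tip is deleted at rate $1$. If this leaves no vertex, the walk \emph{dies}.

\begin{lem}\label{lem:walk}
For every path $\gamma$ from $x$, the expected time that the walk spends at $\gamma$ is $w_S(\gamma)$.
\end{lem}

\begin{proof}
Assume $\gamma$ avoids $S$, and put $u:=\gamma^+$ and $A:=(S\cup\gamma)\setminus\{u\}$. In a forest counted by $Z(A+u)$, a neighbour $y$ of $u$ is connected to $A$, to $u$, or to neither. Summing over $y$ and using \eqref{eq:rec},
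\[
 \Big(1+\sum_{y\sim u}\beta_{uy}\Big)Z(A+u)=Z(A)+\sum_{y\sim u}\beta_{uy}Z(A+u;\,y\conn u)+\sum_{y\sim u,\ y\notin A}\beta_{uy}Z(A+u+y).
\]
Multiply by $\beta^\gamma/Z(S)$. The left side becomes the flow out of $\gamma$ under the measure $w_S$. The three terms on the right become the flows into $\gamma$ by appending, by erasing a loop, and by deleting a tip. When $|\gamma|=1$, the first term is instead the initial mass $1$. These are the equations for the expected occupation times. Their solution is unique because the chain is finite and can die from every state.
\end{proof}

From now on, all weights equal $\beta$ and all degrees are at most $2d$, except when we explicitly add a ghost vertex. Constants $c,C>0$ depend only on $d$ and $\beta$ unless we say otherwise.

\begin{lem}\label{lem:basic}
Let $x\notin S$.
\begin{enumerate}
\item The walk from $x$ dies with probability $g_S(x)\ge c$. The weight $w_S(t)$ is decreasing in $S$, and $w_{S+v}(t)\ge c\,w_S(t)$ if $v\notin t$.
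\item If a path $\gamma$ is cut at an edge or at a vertex into $\gamma_1$ and $\gamma_2$, then $w_S(\gamma)\le Cw_S(\gamma_1)w_S(\gamma_2)$.
\item If $x'\sim x$, then $\tau_S^\ell(x',y)\le C\tau_S^{\ell+1}(x,y)$.
\item The tip visits $y\notin S$ with probability at most $C\tau_S(x,y)$. The walk is absorbed in a set $Q\subseteq S$ with probability $\arb_S(x\conn Q)=\beta\sum_y\tau_S(x,y)\deg_Q(y)$, where $\deg_Q(y)$ counts the neighbours of $y$ in $Q$.
\end{enumerate}
\end{lem}

\begin{proof}
The walk dies at rate $1$ from its initial state, and its total jump rate is at most $1+2d\beta$. So Lemma~\ref{lem:walk} gives item 4 and the first claim of item 1. Enlarging $S$ can only prevent death, so $g_S$ is decreasing in $S$. Item 2 and the rest of item 1 now follow from \eqref{eq:prod} and the bounds $c\le Z(A+v)/Z(A)\le1$. For item 3, cut the paths that contain $x$ at $x$, and prepend $x$ to the others.
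\end{proof}

The walk also makes sense on $\Z^d$, with absorption in a finite set $K$. We mark the resulting quantities with hats, drop $K$ when it is empty, and write $\hat\tau(x):=\hat\tau(0,x)$. They are increasing limits of the quantities in boxes with wired boundary, so \eqref{eq:prod} and the inequalities of Lemma~\ref{lem:basic} remain true. Our only input about the phase transition is the following.

\begin{thm}[{\cite[Theorems 1.2 and 1.3]{BCH}}]\label{thm:BCH}
Let $d\ge3$. There are an integer $L_0\ge2$ and $\beta_0<\infty$ such that the following holds for $\beta\ge\beta_0$. Join every vertex of the torus of side $L_0^N$ to a ghost vertex $\gh$ by an edge of weight $h$, and take $S=\{\gh\}$. As $N\to\infty$ and then $h\downarrow0$, the quantities
\[
 1-g_S(0),\qquad \tau_S(0,x),\qquad g_S(0)^2-\arb_S(0\text{ and }x\text{ lie in distinct free trees})
\]
converge to limits $\theta>0$, $\tau(x)$ and $\sigma(x)$. As $|x|\to\infty$, we have $\tau(x)\sim c_1|x|^{2-d}$ with $c_1>0$, and $\sigma(x)=O(|x|^{4-2d})$.
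\end{thm}

We fix $d\ge7$ and $\beta\ge\beta_0$, and we set $\jb x:=\max(1,\|x\|_\infty)$. The ghost absorbs the walk at rate $h$. So $\theta$ is the probability that the walk on $\Z^d$ never dies, and $\tau=\hat\tau$. The third quantity is minus the derivative of $g_S(0)$ in the weight of the edge $x\gh$. Hence $\sigma(x)$ is the expected time that the tip spends at $x$, restricted to the event that the walk dies. The holding times are independent of the jump chain, so the walk from $0$ on $\Z^d$ satisfies
\begin{equation}\label{eq:input}
 c\jb x^{2-d}\le\hat\tau(x)\le C\jb x^{2-d},\qquad \p(\text{visits $x$, dies})\le C\jb x^{4-2d},\qquad \E[\text{lifetime};\,\text{dies}]\le C.
\end{equation}
In particular, it reaches distance $r$ and then dies with probability at most $Cr^{3-d}$. Define
\[
 U(y,K):=\sum_{v\in K}\jb{y-v}^{2-d},\qquad I(\omega,K):=\sum_{u\in\omega}\sum_{v\in K}\jb{u-v}^{4-2d}.
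\]

\begin{lem}\label{lem:diff}
There are $\varepsilon_k\to0$ such that for all $\ell,k\ge1$ and $r\ge0$, with the last two sums running over paths from $0$,
\[
 \sum_{\|x\|_\infty\ge r}\hat\tau^\ell(x)\le C\ell e^{-cr/\sqrt\ell},\qquad
 \sum_{|\gamma|=\ell}\hat w(\gamma)\le C,\qquad
 \sum_{\gamma\kappa:\ |\gamma|=\ell,\ |\kappa|=k}\hat w(\gamma\kappa)\,U(\kappa^+,\gamma)\le\varepsilon_k .
\]
\end{lem}

\begin{proof}
Add absorption at rate $h:=1/\ell$. By \eqref{eq:input}, this lowers each factor in \eqref{eq:prod} by at most $Ch$, and each factor stays above $c$. So $\hat\tau^\ell\le C\tau_h$, where $\tau_h$ is the two-point function with this absorption.

Work on a large torus with a ghost. Let $H$ be the set of vertices connected to $\gh$, let $\mathcal L_H\ge0$ be the Laplacian of the graph induced on $H$, and put $J:=h+\beta\mathcal L_H$. (Conditioning on $H$ is an idea from \cite{HH}.) By the all minors matrix-tree theorem \cite{Chaiken}, $\det J$ is the weight of the spanning trees of $H+\gh$. Moreover, $J^{-1}(x,y)\det J$ is the weight of its two-tree spanning forests in which $x$ and $y$ lie in the tree without $\gh$. Hence $\tau_{\{\gh\}}=\E J^{-1}$, where $J^{-1}$ is extended by zero.

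We now use the Combes--Thomas argument \cite{CT}. If $\psi$ is $1$-Lipschitz and $p=c\sqrt h$ with $c$ small, then
\[
 (f,e^{p\psi}Je^{-p\psi}f)\ge\big(h-2d\beta(\cosh p-1)\big)\|f\|_2^2\ge\tfrac h2\|f\|_2^2 .
\]
So $e^{p\psi}J^{-1}e^{-p\psi}$ has norm at most $2/h$. Test this against constant functions, with $\psi(x)$ the cyclic distance from the coordinate $x_i$ to $0$, and let the torus grow. Fatou's lemma gives $\sum_x\tau_h(x)\cosh(px_i)\le2/h$, which implies the first bound.

Call the second sum $s_\ell$. Cutting gives $\sqrt{s_\ell}\le C(s_i+s_{\ell+1-i})$ for $1\le i\le\ell$. Average over $i$ and use the first bound with $r=0$. For the third sum, cut at the vertex $v\in\gamma$ that appears in $U$. This gives the bound $C\sum_x(\hat\tau-\hat\tau^k)(x)\jb x^{2-d}$, which tends to zero by dominated convergence.
\end{proof}

Adding $K$ to the absorbing set lowers a death probability by at most the probability of visiting $K$ and dying. So \eqref{eq:prod} and \eqref{eq:input} give
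\begin{equation}\label{eq:inter}
 \hat w_K(\omega)\ge\hat w(\omega)\big(1-CI(\omega,K)\big).
\end{equation}

\begin{lem}\label{lem:bridge}
There are $\delta_0,\ell_0>0$ such that if $L\le\|y-y'\|_\infty\le4L$ and $U(y,K)+U(y',K)\le4\delta_0$, then $\hat\tau_K^{\ell_0L^2}(y,y')\ge cL^{2-d}$.
\end{lem}

\begin{proof}
The paths from $y$ to $y'$ have total $\hat w$-weight at least $cL^{2-d}$. Those through $u$ have weight at most
\[
 C\hat\tau(u-y)\hat\tau(y'-u)\le CL^{2-d}\big(\jb{u-y}^{2-d}+\jb{u-y'}^{2-d}\big).
\]
Summing the left side gives $\sum\hat w(\omega)|\omega|\le CL^{4-d}$. Summing the right side against $\jb{u-v}^{4-2d}$ gives $\sum\hat w(\omega)I(\omega,K)\le C\delta_0L^{2-d}$. Now use \eqref{eq:inter}, with $\ell_0$ large and $\delta_0$ small.
\end{proof}

\section{From the lattice to the torus}

Here we show that the walk on $\Lambda$ resembles the walk on $\Z^d$ once enough vertices are wired. From now on $L$ is large. For $S\subseteq\Lambda$, define
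\[
 y_S:=\E_S\sum_{T\text{ free}}|T|,\qquad m_S:=\frac1n\E_S\sum_{T\text{ free}}|T|^2,\qquad \rho_S:=\frac1n\E_S\sum_{T\text{ free}}|T|^3 .
\]
Thus $y_S=\sum_xg_S(x)$ and $m_S=\frac1n\sum_x\chi_S(x)$. Each of the three is a sum of weights $w_S(t)$, so is decreasing in $S$. Call $S$ \emph{admissible} if $m_S\le\bar m:=n^{9/20}$.

Differences of points of $\Lambda$ are represented by shortest vectors. Sets and trees in $\Z^d$ are projected to $\Lambda$ when they appear in $w$ or $g$, and $w_S(t):=0$ if the projection is not injective on $t$. Say that the walk on $\Lambda$ \emph{wraps} when it erases a non-contractible loop. Until then, it lifts to the walk on $\Z^d$. Let $\eta_S$ be the maximum, over starting points, of the probability that the walk absorbed in $S$ wraps and later dies. Then
\begin{equation}\label{eq:upper}
 g_{S\cup K}(x)\le\hat g_K(x)+\eta_S .
\end{equation}
Conversely, if $K$ agrees with the preimage of $A\subseteq\Lambda$ within distance $r<L/2$ of $x$, then
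\begin{equation}\label{eq:lower}
 g_A(x)\ge\hat g_K(x)-Cr^{3-d}.
\end{equation}

\begin{lem}\label{lem:torus}
Let $S$ be admissible and put $M:=\max(m_S,n^{3/10})$.
\begin{enumerate}
\item $(\tau_S-\tau_S^{dL^2})(x,y)\le C\chi_S(y)/n$, and $\chi_S(x)\le CM$.
\item $(\tau_S-\tau_S^k)(x,y)\le C(\hat\tau-\hat\tau^k)(y-x)+CM/n$ for all $k\ge0$.
\item The paths from $x$ with more than $\ell$ vertices have total $w_S$-weight at most $CMe^{-c\ell/M}$.
\item $\eta_S\le Cn^{-11/20}$. Hence $w_{S\cup K}(t)\le(1+Cn^{-1/20})\hat w_K(t)$ whenever $|t|\le\sqrt n$.
\end{enumerate}
\end{lem}

\begin{proof}
We use downward induction on $S$, the case $S=\Lambda$ being trivial. Pick $v\notin S$. From the induction hypothesis we use only that $\eta_{S+v}\le n^{-1/2}$, so the constants do not deteriorate. We claim that
\begin{equation}\label{eq:weak}
 w_S(\gamma)\le C\hat w(\gamma)\qquad\text{if }|\gamma|\le\sqrt n .
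\end{equation}
If $v\in\gamma$, apply \eqref{eq:prod} with $v$ listed first and bound the other factors by \eqref{eq:upper}. If $v\notin\gamma$, use $w_S(\gamma)\le Cw_{S+v}(\gamma)$ and bound all the factors by \eqref{eq:upper}.

Let $P$ be the projection of $L^{-2}\hat\tau^{L^2}$ to $\Lambda$, and put $q:=d/(d-1)$. Tile $\Z^d$ by cubes of side $L$ centred at the points $Lz$. On the central cube, $\hat\tau^{L^2}$ has $\ell^q$ norm at most $CL$ by \eqref{eq:input}. On any other cube, its supremum is at most $CL^{2-d}$ and its sum is at most $CL^2e^{-c|z|}$ by Lemma~\ref{lem:diff}, so its $\ell^q$ norm is at most $CLe^{-c|z|}$. Thus $\|P\|_q\le C/L$, and Young's inequality gives $P^{*d}\le C/n$. From a path with more than $dL^2$ vertices, cut $d$ initial pieces at vertices, and average over the size of each piece in $\{1,\dots,L^2\}$. By \eqref{eq:weak},
\[
 (\tau_S-\tau_S^{dL^2})(x,y)\le C\sum_zP^{*d}(z-x)\tau_S(z,y)\le C\chi_S(y)/n .
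\]
Summing over $y$ gives $\chi_S(x)\le CL^2+Cm_S$. Since $L^2\le n^{2/7}$, this proves item 1.

Call a path \emph{long} if it has more than $dL^2$ vertices or the ends of its lift are at distance at least $L/2$. The long paths from $x$ to $y$ with at most $dL^2$ vertices have weight at most $CL^{2-d}\log^4L$. This follows from \eqref{eq:weak}, using \eqref{eq:input} for the lifts of $y$ within distance $L\log^2L$ and Lemma~\ref{lem:diff} for the rest. So by item 1, all long paths from $x$ to $y$ together have weight at most $CM/n$. With \eqref{eq:weak}, this proves item 2.

Let $s(\ell)$ be the maximum over $x$ of the weight in item 3. Cutting after $i$ vertices and averaging over $i\le k$ gives $s(\ell+k)\le CMk^{-1}s(\ell)$. Take $k=\lceil2CM\rceil$ to obtain item 3.

A wrap that results in the state $\gamma$ occurs from a state $\gamma\omega$, where $\omega$ is a long path between neighbours of $\gamma^+$. So the expected number of such wraps is at most $Cw_S(\gamma)M/n$. Decomposing at the last wrap, the walk from $x$ wraps and dies with probability at most
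\[
 \frac{CM}n\sum_{\gamma:\ \gamma^-=x}w_S(\gamma)\,\p(\text{the walk on $\Z^d$ started from the lift of $\gamma$ dies}).
\]
By \eqref{eq:weak}, the terms with $|\gamma|\le\sqrt n$ sum to at most $C\,\E[\text{lifetime};\,\text{dies}]\le C$. The other terms sum to $o(1)$ by item 3. So $\eta_S\le Cn^{-11/20}\le n^{-1/2}$, which closes the induction. The last claim follows from \eqref{eq:prod} and \eqref{eq:upper}.
\end{proof}

\begin{lem}\label{lem:add}
Let $S$ be admissible and $K\subseteq\Lambda$.
\begin{enumerate}
\item $w_{S\cup K}(\omega)\ge w_S(\omega)\big(1-CI(\omega,K)-Cn^{-11/20}|\omega|\big)$ for every path $\omega$.
\item If $m_S\ge n^{3/10}$ and $|K|\le\sqrt n$, then $m_{S\cup K}\ge(1-Cn^{-1/20})m_S$.
\item If $S\setminus\{v\}$ is not admissible for some $v$, then $m_S\ge c\bar m$.
\item $y_S-y_{S\cup K}\le C(|K|+\sqrt n)$ and $|y_S-(1-\theta)n|\le C(|S|+\sqrt n)$.
\end{enumerate}
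\end{lem}

\begin{proof}
Let $A\supseteq S$. A walk that visits $K$ and dies either wraps or lifts to $\Z^d$, so
\[
 g_A(u)-g_{A\cup K}(u)\le CI(\{u\},K)+\eta_S .
\]
This gives item 1, by \eqref{eq:prod}, and the first half of item 4. The second half follows in the same way from
\[
 1-\theta-CI(\{u\},S)-CL^{3-d}\le g_S(u)\le1-\theta+\eta_S .
\]
The paths through a given vertex have total weight at most $Cm_S^2$ when $m_S\ge n^{3/10}$. Summing item 1 therefore gives $m_S-m_{S\cup K}\le Cm_S^2(|K|/n+n^{-11/20})$, which implies item 2. For item 3, put $A:=S\setminus\{v\}$. Separating the paths through $v$ gives $\chi_A(x)\le C\chi_S(x)+C\chi_A(v)$, and $\chi_A(v)\le1+\beta\sum_{y\sim v}\chi_S(y)$. So $\bar m<m_A\le C\max(m_S,n^{3/10})$.
\end{proof}

\section{The third moment via gluing}

Our aim in this section is to show that $\rho_S/m_S^3$ is asymptotically a constant, whatever the shape of $S$. We first show that the start of a typical free path does not feel $S$. Let $L\to\infty$ along any sequence. For each $L$, take an admissible set $S$ and a function $b\ge0$ on $\Lambda$ such that $f(x):=\sum_y\tau_S(x,y)b(y)$ satisfies
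\begin{equation}\label{eq:hyp}
 \sum f=n,\qquad \max f=O(1),\qquad \sum b=o(n/L^2).
\end{equation}
Constants may now depend on the bound for $f$. Let $\Omega$ be a random path with law $w_S(\omega)b(\omega^+)/n$. Let $\cP_i$ be the set of $i$-vertex paths in $\Z^d$ modulo translation by $L\Z^d$. The probability that the lift of $\Omega$ begins with $\gamma\in\cP_i$ is
\[
 \mu(\gamma)=\tfrac1n w_S(\gamma)\phi(\gamma),\qquad \phi(\gamma):=b(\gamma^+)+\beta\sum_{y\sim\gamma^+}\sum_z\tau_{S\cup\gamma}(y,z)b(z).
\]
The walk on $\Z^d$ visits each path finitely often, so on survival it converges to an infinite path. Start it from a uniform point of a fundamental domain and condition it to survive. By decomposing at the last visit to $\gamma$, the limit begins with $\gamma$ with probability
\[
 \pi(\gamma)=\tfrac1n\hat w(\gamma)\hat\phi(\gamma),\qquad \hat\phi(\gamma):=\frac\beta\theta\sum_{y\sim\gamma^+}\p(\text{the walk from $y$ never dies and never meets $\gamma$}).
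\]
Both $\phi$ and $\hat\phi$ decrease when vertices are prepended to $\gamma$. In particular, $\phi(\gamma)\le f(\gamma^+)/g_S(\gamma^+)\le C$ if $\gamma$ avoids $S$. So $\mu(\gamma)$ and $\pi(\gamma)$ are both at most $C\hat w(\gamma)/n$ when $|\gamma|\le\sqrt n$.

\begin{lem}\label{lem:tv}
For each fixed $i$, we have $\sum_{\gamma\in\cP_i}|\mu(\gamma)-\pi(\gamma)|\to0$. In particular, $\sum_x|f(x)-1|=o(n)$.
\end{lem}

\begin{proof}
Put $D:=\pi-\mu$ and $V_i:=\sum_{\cP_i}\max(D,0)\le1$. The sum of $D$ over the one-step extensions of $\gamma$ is at least $D(\gamma)$, so $V_i$ is increasing in $i$. For $i=O(L^2)$, we have $\p(|\Omega|<i)\le Ci\sum b/n=o(1)$. It therefore suffices to prove that $V_i\to0$ for fixed $i$. Suppose instead that $V_{i_0}\ge4\delta>0$ along a subsequence. We will glue paths with $D\le0$ to paths with $D>0$, and so force $V_i$ to exceed $1$.

Fix $R$, large in terms of $\delta$. Call an end of a path $\gamma$ \emph{open} if some $R$-vertex path avoiding $\gamma$ runs from a neighbour of that end to a point $y$ with $U(y,\gamma)\le\delta_0$. The constants $c$ below may depend on $\delta$ and $R$, but not on $i$ or $k$.

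\emph{Step 1: the first piece.} For $i_0\le i=O(L^2)$, let $\mathcal A_i$ be the set of $\gamma\in\cP_i$ with $D(\gamma)\le0$ and open tip. The set $\{D\le0\}$ has $\mu$-mass at least $V_i-o(1)$. By the third bound of Lemma~\ref{lem:diff}, the next $R$ vertices of $\Omega$ show that the tip is open, except with probability $C\varepsilon_R/\delta_0+o(1)\le\delta$. Thus $\mu(\mathcal A_i)\ge2\delta$, and so
\begin{equation}\label{eq:A}
 \sum_{\gamma\in\mathcal A_i}\hat w(\gamma)\ge cn .
\end{equation}

\emph{Step 2: the last piece.} Let $\mathcal B_k$ be the set of $\gamma'\in\cP_k$ with $D(\gamma')>0$ and open first vertex. We claim that for every large fixed $k$ and all large $L$,
\begin{equation}\label{eq:B}
 \sum_{\gamma'\in\mathcal B_k}D(\gamma')\ge c .
\end{equation}
Write the paths in $\cP_{R+k}$ as $\kappa\gamma'$ with $|\kappa|=R$. By Lemma~\ref{lem:diff} and reversal, those for which the first vertex of $\gamma'$ is not open have $\pi$-mass at most $\delta$. Moreover,
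\[
 \pi(\kappa\gamma')\le\beta\hat w_{\gamma'}(\kappa)\pi(\gamma'),\qquad \mu(\kappa\gamma')=\E\big[\beta w_{S\cup\Omega}(\kappa);\ \Omega\text{ begins with }\gamma'\big].
\]
Take $r\ge2R$. Suppose that the ball of radius $r$ around $\Omega^-$ contains no vertex of $S$ and no vertex of $\Omega$ after the $k$th. Then \eqref{eq:lower} gives $w_{S\cup\Omega}(\kappa)\ge\hat w_{\gamma'}(\kappa)-C_Rr^{3-d}$.

We check that this supposition is likely. Item 4 of Lemma~\ref{lem:basic} and the symmetry of $\tau_S$ give $\beta\sum_y\deg_S(y)f(y)\le\sum b$. So by item 3 of that lemma, the ball meets $S$ with probability at most $C_r\sum b/n=o(1)$. By item 2 of Lemma~\ref{lem:torus}, it contains a late vertex of $\Omega$ with probability at most $C\sum_{\|u\|_\infty\le r}(\hat\tau-\hat\tau^k)(u)+o(1)$. Choosing $r$ and then $k$ large, we obtain $D(\kappa\gamma')\le\beta\hat w_{\gamma'}(\kappa)D(\gamma')$ up to errors whose sum is at most $\delta$. Since $V_{R+k}\ge4\delta$, it follows that $2\delta\le\beta(2d)^R\sum_{\mathcal B_k}D$, which is \eqref{eq:B}.

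\emph{Step 3: gluing.} Fix a representative of $\gamma\in\mathcal A_i$. Represent each $\gamma'\in\mathcal B_k$ so that its first vertex $z$ lies in $\gamma^++[2L,3L)^d$. The sum of $U(z,\gamma)$ over this cube is $O(L^4)$. Since $D\le\pi$, we may discard every $\gamma'$ with $U(z,\gamma)>1/L$ at a cost of $O(L^5/n)=o(1)$ in \eqref{eq:B}.

For each remaining $\gamma'$, \eqref{eq:inter} gives $\hat w_{\gamma'}(\gamma)\ge\hat w(\gamma)/2$. The two paths that witness openness avoid $\gamma\cup\gamma'$, and their far ends satisfy the hypotheses of Lemma~\ref{lem:bridge} with $K=\gamma\cup\gamma'$. By that lemma and item 3 of Lemma~\ref{lem:basic},
\begin{equation}\label{eq:mid}
 \sum_\omega\hat w_{\gamma'}(\gamma\omega)\ge cL^{2-d}\hat w(\gamma),
\end{equation}
where the sum is over $\omega$ such that $\zeta:=\gamma\omega\gamma'$ is a path and $|\omega\gamma'|\le(\ell_0+1)L^2$. For such $\zeta$, we have $\hat\phi(\zeta)\ge\hat\phi(\gamma')-CU(\zeta^+,\gamma\omega)$. By item 4 of Lemma~\ref{lem:torus}, we also have $\mu(\zeta)\le(1+o(1))\beta\hat w_{\gamma'}(\gamma\omega)\mu(\gamma')$. Hence
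\[
 D(\zeta)\ge\beta\hat w_{\gamma'}(\gamma\omega)D(\gamma')-\frac Cn\hat w(\zeta)\big(U(\zeta^+,\gamma\omega)+o(1)\big).
\]
Sum over $(\gamma,\omega,\gamma')$, noting that distinct triples give distinct paths $\zeta$. By \eqref{eq:A}, \eqref{eq:B} and \eqref{eq:mid}, the main terms sum to at least $cL^2$. By Lemma~\ref{lem:diff}, the errors sum to at most $CL^2(\varepsilon_k+o(1))$. Fix $k$ large. Then for some $i'\in(i,i+(\ell_0+1)L^2]$, the paths $\zeta$ with $i'$ vertices have $\sum D(\zeta)\ge c$. They all extend paths with $D\le0$, so $V_{i'}\ge V_i+c$. Repeating this a bounded number of times contradicts $V_i\le1$.
\end{proof}

\begin{lem}\label{lem:cubic}
There is $a\in(0,\infty)$ such that $\rho_S=(a+o(1))m_S^3$, uniformly over sets $S$ with $n^{3/10}\le m_S\le\bar m$.
\end{lem}

\begin{proof}
Take any sequence of such sets and write $m:=m_S$. Then $b:=1/m$ satisfies \eqref{eq:hyp}. Since $f$ vanishes on $S$, Lemma~\ref{lem:tv} gives $|S|=o(n)$. Let $X$ be uniform in $\Lambda$. By \eqref{eq:upper} and \eqref{eq:lower}, $w_S(X+t)\to\hat w(t)$ in probability for each fixed tree $t$. Lemma~\ref{lem:tv} then gives $\phi(X+\kappa)\to\hat\phi(\kappa)$ in probability for each fixed path $\kappa$.

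Three vertices of a tree span a \emph{tripod}, which consists of a centre $z$ and disjoint legs $\omega_1,\omega_2,\omega_3$ that are empty or start at neighbours of $z$. So $n\rho_S$ is the total weight of all tripods. Fix $R$. Tripods having a leg with fewer than $R$ vertices contribute $O(nm^2)$. For the others, let $\kappa_p$ be the first $R$ vertices of $\omega_p$, and let $t$ be the tripod with legs $\kappa_1,\kappa_2,\kappa_3$. By monotonicity, the weight of the full tripod is at most
\begin{equation}\label{eq:tripod}
 w_S(t)\prod_p\frac{w_S(\omega_p)}{w_S(\kappa_p)}\le\beta^3\prod_pw_S(\omega_p).
\end{equation}
Sum the left side over $t$ and over all extensions $\omega_p$ of $\kappa_p$, disjoint or not. The result is
\[
 m^3\sum_tw_S(t)\prod_p\phi(\kappa_p)=(a_R+o(1))nm^3,\qquad a_R:=\sum_{t\text{ centred at }0}\hat w(t)\prod_p\hat\phi(\kappa_p).
\]

We now bound the overcount. Apply item 1 of Lemma~\ref{lem:add} to the path $\omega_p\setminus\kappa_p$ and the admissible set $S\cup\kappa_p$, for each $p$. The error for one triple is at most the right side of \eqref{eq:tripod} times
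\[
 C\sum_p\Big(I\big(\omega_p\setminus\kappa_p,\ \{z\}\cup\textstyle\bigcup_{q\ne p}\omega_q\big)+n^{-11/20}|\omega_p|\Big).
\]
Given their starting points $x_p$, the triples with $u\in\omega_1\setminus\kappa_1$ and $v\in\omega_2$ have total product weight at most $Cm^3(\tau_S-\tau_S^R)(x_1,u)\tau_S(x_2,v)$. The kernel $\jb{\cdot}^{4-2d}$ is summable and $\hat\tau\in\ell^2$. So by Young's inequality and item 2 of Lemma~\ref{lem:torus}, the total error is at most
\[
 Cnm^3\big(\|\hat\tau-\hat\tau^R\|_2+mn^{-1/2}\big).
\]
Thus every limit point of $\rho_S/m^3$, along any sequence, is within $C\|\hat\tau-\hat\tau^R\|_2$ of $a_R$. Letting $R\to\infty$ shows that there is only one limit point $a$, and that it is finite.

It remains to show that $a>0$. Fix a large $v\in\Z^d$, and let $B$ be the box of radius $3\|v\|_\infty$ around $x$. Consider the probability that three paths starting at $x$, $x+v$ and $x+2v$ lie in distinct free trees. Sum it over the paths and over all $x$ with $B\cap S=\emptyset$. By Lemma~\ref{lem:tv}, item 1 of Lemma~\ref{lem:add} and item 2 of Lemma~\ref{lem:torus}, the sum is at least $nm^3(1-C\jb v^{4-d}-o(1))\ge nm^3/2$. Discard the part of each path before its last vertex in $B$. Summing over the discarded parts costs a bounded factor. Now join the three new starting points by the minimal subtree of a fixed spanning tree of $B$. This produces a tripod centred in $B$, and by \eqref{eq:prod} it changes the weight by a factor bounded in terms of $v$. The tripod and $x$ determine the shortened paths, and there are at most $|B|$ choices of $x$. So $\rho_S\ge c_vm^3$.
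\end{proof}

\section{Mesoscopic trees}

We now explore the arboreal gas $F$ on $\Lambda$ and identify the trees whose size is of order $n^{2/3}$. Let $X_1,X_2,\dots$ be independent uniform vertices, called \emph{marks}. The \emph{skeleton} $F_j$ consists of the first $j$ marks and all paths of $F$ between them. Let $S_j$ be its vertex set, and let $\cF_j$ be generated by $X_1,\dots,X_j$ and $F_j$. Given $\cF_j$, the other edges of $F$ have law $\arb_{S_j}$, and the free trees are the unmarked ones. Write $y_j,m_j,\rho_j$ for the quantities associated with $S_j$. A tree $T$ receives the next mark with probability $|T|/n$, so
\begin{equation}\label{eq:drift}
 \E[y_j-y_{j+1}\mid\cF_j]=m_j,\qquad \E[m_j-m_{j+1}\mid\cF_j]=\rho_j/n .
\end{equation}
We say an event is \emph{very likely} if it fails with probability $O(n^{-k})$ for every $k$.

\begin{lem}\label{lem:ode}
It is very likely that $m_j=(1+o(1))\sqrt{n/(2aj)}$ uniformly for $n^{0.33}\le j\le n^{0.35}$.
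\end{lem}

\begin{proof}
The set $S_{j+1}\setminus S_j$ is empty, a single vertex, or a path of $F$ attached to $S_j$. Add its vertices to $S_j$ one at a time, starting from the attached end. Call the step \emph{irregular} if more than $\sqrt n$ vertices are added while the current set is admissible. At most $n$ paths of $F$ are attached to $S_j$, and given that a particular one $\gamma$ is present, the remaining edges have law $\arb_{S_j\cup\gamma}$. So by item 3 of Lemma~\ref{lem:torus}, the step is irregular with conditional probability at most $Cn^3e^{-cn^{1/20}}$.

Let $j_*$ be the first $j$ for which $S_j$ is admissible. Since $y_\emptyset=n$, item 4 of Lemma~\ref{lem:add} shows that $j_*\ge1$. Suppose $j<j_*$. Adding vertices one at a time gives a set $S\supseteq S_j$ with $c\bar m\le m_S\le\bar m$, by item 3 of Lemma~\ref{lem:add}. So $\rho_j\ge\rho_S\ge c\bar m^3$ by Lemma~\ref{lem:cubic}. Jensen's inequality gives $\rho_j\ge m_j^2$, and hence $\rho_j\ge c\bar m^{3/2}m_j$. Now \eqref{eq:drift} implies
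\[
 \p(j_*>j)\le\E[m_j;\,j_*>j]\le n\exp(-cjn^{-13/40}).
\]
So it is very likely that $j_*\le n^{0.328}$. If the step to $S_{j_*}$ is regular, then $m_{j_*}\ge c\bar m$ by items 2 and 3 of Lemma~\ref{lem:add}.

For $j\ge j_*$ with $m_j\ge n^{0.32}$, put $\Delta_j:=m_{j+1}^{-2}-m_j^{-2}$ if the step is regular. In all other cases put $\Delta_j:=0$. Item 2 of Lemma~\ref{lem:add}, Lemma~\ref{lem:cubic} and \eqref{eq:drift} show that for these $j$,
\[
 0\le\Delta_j\le Cn^{-0.69},\qquad \E[\Delta_j\mid\cF_j]=(2a+o(1))/n .
\]
Freedman's inequality \cite{Freedman} says that a martingale with increments bounded by $B$ and total conditional variance at most $s$ moves by $z$ or more with probability at most $2\exp(-z^2/(2s+2Bz))$. Apply it with $B=Cn^{-0.69}$, $s=CBj/n$ and $z=j/(n\log n)$. It is then very likely that, for every $j$ in the stated range, $\sum_{i<j}\Delta_i$ is within $o(j/n)$ of its compensator. Since $m_{j_*}^{-2}\le Cn^{-0.9}$, the process $m_j$ cannot fall below $n^{0.32}$ by time $n^{0.35}$. As $j_*=o(j)$, we conclude that $m_j^{-2}=(2a+o(1))j/n$.
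\end{proof}

\begin{lem}\label{lem:skeleton}
Let $n^{0.33}\le j\le n^{0.35}$.
\begin{enumerate}
\item It is very likely that every component of $F_j$ with $N$ marks has at most $3N\sqrt{n/j}\log^2n$ vertices.
\item If $j\sim sn^{1/3}$ with $s>0$ fixed, then $n^{-2/3}(y_j-(1-\theta)n)\to-\sqrt{2s/a}$ in probability.
\end{enumerate}
\end{lem}

\begin{proof}
Condition on the marks. The possible values of $F_j$ are the forests $E$ that contain the marks and in which every vertex of degree at most one is marked. The probability of $E$ is proportional to $\beta^EZ(E)$. Marks and branch points divide a component with $N$ marks into at most $2N$ segments. Deleting the interior $\omega$ of a segment gives another possible value $E'$, and $\p(F_j=E)=\beta^2w_{E'}(\omega)\p(F_j=E')$. So the expected number of segments with more than $\ell:=\sqrt{n/j}\log^2n$ interior vertices is at most $C\,\E\sum_{|\omega|>\ell}w_{S_j}(\omega)$. This sum never exceeds $n^2$. By Lemma~\ref{lem:ode} and item 3 of Lemma~\ref{lem:torus}, it is very likely at most $Cn^2e^{-c\log^2n}$. This proves item 1.

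Put $j_0:=\lceil n^{0.33}\rceil$. By item 1 of this lemma and item 4 of Lemma~\ref{lem:add}, it is very likely that $y_{j_0}=(1-\theta)n+o(n^{2/3})$. A regular step from an admissible set has $0\le y_i-y_{i+1}\le C\sqrt n$. By \eqref{eq:drift} and Lemma~\ref{lem:ode}, the conditional means of the regular decrements between $j_0$ and $j$ very likely sum to $(1+o(1))\sqrt{2nj/a}$. Their conditional variances then sum to $O(n^{7/6})=o(n^{4/3})$, which proves item 2.
\end{proof}

Set $x_T:=n^{-2/3}|T|$ and $\alpha:=(2\pi a)^{-1/2}$, so that $\int x^2e^{-sx}\,\nu(dx)=(2as)^{-1/2}$. Let the marks arrive at the times of an independent Poisson process of rate $n^{1/3}$, and let $j(s)$ be their number at time $s$. Given $F$, the trees receive marks according to independent Poisson processes of rates $x_T$.

\begin{lem}\label{lem:poisson}
The point process $\sum_T\delta_{x_T}$ converges in law to $\sum_i\delta_{\xi_i}$ in the vague topology on $(0,\infty)$.
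\end{lem}

\begin{proof}
Let $\Phi\ge0$ be bounded by a power of $n$ and determined by the marks, arrival times and skeleton up to time $s$. By Lemma~\ref{lem:ode},
\begin{equation}\label{eq:mecke}
 \E\Big[\Phi\sum_{T\text{ unmarked at time }s}x_T^2\Big]=n^{-1/3}\E[\Phi\,m_{j(s)}]=\big((2as)^{-1/2}+o(1)\big)\E\Phi+o(1).
\end{equation}
We prove by induction on $k$ that for all integers $p_1,\dots,p_k\ge2$,
\begin{equation}\label{eq:moments}
 \E\sum_{\text{distinct trees }t_1,\dots,t_k}\ \prod_{i=1}^kx_{t_i}^{p_i}e^{-ix_{t_i}}\longrightarrow\prod_{i=1}^k\int x^{p_i}e^{-ix}\,\nu(dx).
\end{equation}
Let $\Phi$ be $\prod_{i<k}p_i!$ times the number of tuples of distinct trees $t_1,\dots,t_{k-1}$ such that each $t_i$ has exactly $p_i$ marks at time $i$. For every $s>k-1$, the induction hypothesis and \eqref{eq:mecke} give \eqref{eq:moments} with the last factor replaced by $x^2e^{-sx}$ on both sides. Both sides are Laplace transforms in $s$, so their derivatives at $s=k$ also converge. This completes the induction.

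A product of gamma distributions is determined by its moments. So \eqref{eq:moments} shows that the $k$th factorial moment measure of $\sum_T\delta_{x_T}$ converges vaguely to $\nu^{\otimes k}$ for every $k$. The lemma follows by the method of moments.
\end{proof}

\section{The giant tree}

Vague convergence says nothing about trees much larger than $n^{2/3}$, so we treat these separately. Call a tree \emph{large} if it has more than $n^{2/3}\log^4n$ vertices.

\begin{lem}\label{lem:unique}
With probability tending to one, there is at most one large tree.
\end{lem}

\begin{proof}
Take $j:=\lceil n^{1/3}\rceil$ and $S:=S_j$. By Chernoff's bound, it is very likely that the number $N_T$ of marks in each tree satisfies
\begin{equation}\label{eq:chernoff}
 j|T|/(2n)-\log^2n\le N_T\le2j|T|/n+\log^2n .
\end{equation}
We work on the very likely event in $\cF_j$ on which Lemma~\ref{lem:ode} and item 1 of Lemma~\ref{lem:skeleton} apply at time $j$, and \eqref{eq:chernoff} has conditional probability at least $1/2$.

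Let $Q$ be a component of $F_j$, with $N_Q$ marks. Put $h_Q(x):=\arb_S(x\conn Q)$ and $M_Q:=\sum_xh_Q(x)$. Then $N_Q\le4jM_Q/n+\log^2n$. Let $Q_*$ maximise $M_Q$, and call $Q$ \emph{heavy} if $Q\ne Q_*$ and $M_Q\ge n^{2/3}\log^2n$. A heavy component has $|Q|\le CM_Qn^{-1/3}\log^2n=o(M_Q/L^2)$. We claim that it also satisfies, uniformly,
\begin{equation}\label{eq:square}
 \sum_xh_Q(x)^2\le(\theta/2+o(1))M_Q .
\end{equation}
Indeed, $h_Q=\mathbf 1_Q+\tau_Sb$ with $b:=\beta\deg_Q$. By item 1 of Lemma~\ref{lem:torus}, $h_Q$ is at most $C_0M_Q/n$ plus a function whose sum is $O(L^2|Q|)=o(M_Q)$, where $C_0$ is a constant. This proves \eqref{eq:square} if $C_0M_Q/n\le\theta/2$. Otherwise a multiple of $b$ satisfies \eqref{eq:hyp}, so Lemma~\ref{lem:tv} gives $\sum h_Q^2=(M_Q/n+o(1))M_Q$. Since $Q\ne Q_*$, item 4 of Lemma~\ref{lem:add} gives $2M_Q\le n-y_j=(\theta+o(1))n$, and \eqref{eq:square} follows.

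Fix $v\in\Z^d$. Condition on the path from $x$ to $Q$, and run the walk from $x+v$. By items 2 and 4 of Lemma~\ref{lem:basic},
\[
 \arb_S(x\conn Q,\ x+v\conn S\setminus Q)\ge h_Q(x)\big(1-g_S(x+v)-h_Q(x+v)\big)-C\sum_z\tau_S(x,z)\tau_S(x+v,z)h_Q(z).
\]
Sum over $x$, using \eqref{eq:upper}, \eqref{eq:square} with Cauchy--Schwarz, and item 2 of Lemma~\ref{lem:torus}. For heavy $Q$, the result is at least $(\theta/2-C\jb v^{4-d}-o(1))M_Q$. We fix $v$ so that this is at least $\theta M_Q/4$.

On the other hand, suppose that $x$ and $x+v$ lie in distinct marked trees. Add to $F$ the edges of a fixed shortest path from $x$ to $x+v$ in order, skipping any that would close a cycle. The skeleton of the new forest meets this path. The map is boundedly many-to-one and changes weights by a bounded factor. So the expected number of such $x$ is at most $C\,\E|S|\le Cn^{2/3}\log^2n$.

Combining the two estimates with Markov's inequality, with probability tending to one every $Q\ne Q_*$ has $M_Q\le n^{2/3}\log^3n$, and hence $N_Q\le C\log^3n$. By \eqref{eq:chernoff}, only the tree containing $Q_*$ can then be large.
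\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm}]
Let $n^{2/3}\le k\le n^{2/3}\log^4n$. A tree with size in $[k,2k]$ avoids the first $\lceil n/k\rceil$ marks with probability at least $c$. So by Lemma~\ref{lem:ode}, the expected number of such trees is at most $Cnk^{-2}\E m_{\lceil n/k\rceil}\le Cnk^{-3/2}$. Summing over dyadic $k$ shows that the maximum of $x_T$ over the trees that are not large is tight. By Lemma~\ref{lem:poisson}, the ordered values of $x_T$ over these trees converge to $(\xi_i)_{i\ge1}$.

Let $B$ be the total size of the large trees. Fix $s>0$, and let $Y$ be the total size of the trees that are unmarked at time $s$. With probability tending to one, every large tree is marked at time $s$, in which case
\[
 \frac{\theta n-B}{n^{2/3}}=\sum_{T\text{ marked, not large}}x_T+\frac{y_{j(s)}-(1-\theta)n}{n^{2/3}}+\frac{Y-y_{j(s)}}{n^{2/3}} .
\]
In the first term, the trees with $x_T\le\varepsilon$ contribute at most $s\,\E\sum_{x_T\le\varepsilon}x_T^2\le Cs\sqrt\varepsilon+o(1)$ in expectation, by \eqref{eq:mecke} at time $1/\varepsilon$. So this term converges, jointly with the ordered sizes, to the sum of the points $\xi_i$ that remain when each is kept independently with probability $1-e^{-s\xi_i}$. By Lemma~\ref{lem:skeleton}, the second term converges to $-\sqrt{2s/a}=-\int x(1-e^{-sx})\,\nu(dx)$. The sum of these two limits differs from $W$ by a centred variable of variance $\int x^2e^{-sx}\,\nu(dx)=(2as)^{-1/2}$.

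For the third term, monotonicity gives
\[
 \arb_S(x\text{ and }y\text{ both lie in free trees})=\tau_S(x,y)+g_S(x)g_{S+x}(y)\le\tau_S(x,y)+g_S(x)g_S(y).
\]
So given the skeleton, the third term is centred and has variance at most $n^{-1/3}m_{j(s)}$, which converges to $(2as)^{-1/2}$ in probability. Letting $s\to\infty$, we find that $n^{-2/3}(\theta n-B)$ converges to $W$, jointly with the ordered sizes. In particular, $B>0$ with probability tending to one. By Lemma~\ref{lem:unique}, $T_1$ is then the only large tree, so $B=|T_1|$. Both items follow.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
We have $\nu([x,\infty))=\frac23\alpha x^{-3/2}$, which gives item 1. The variables $\Gamma_k:=\frac23\alpha\xi_k^{-3/2}$ are the arrival times of a Poisson process of rate one. Hence the variables $(\xi_{k+1}/\xi_k)^{3k/2}=(\Gamma_k/\Gamma_{k+1})^k$ are independent and uniform on $[0,1]$, which gives item 2.
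\end{proof}

\end{document}
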